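\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Op}{\mathcal{O}p}
\newcommand{\dd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fl}{\operatorname{Fl}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{The symplectic Whitney trick and overtwisted ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Whitney trick for closed symplectic submanifolds of codimension two in any symplectic manifold of dimension at least six with a concave overtwisted end: smooth disjunctions can be achieved by Hamiltonian isotopies. We deduce the existence $h$-principle for codimension-two isosymplectic embeddings of closed manifolds into such targets. For an arbitrary target, the $h$-principle holds once an isotropic submanifold of the source is allowed to collapse to a point.
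\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to prove a Whitney trick, and an existence $h$-principle, for closed symplectic submanifolds of codimension two.

M.~Gromov showed that isosymplectic and isocontact embeddings of closed manifolds are governed by algebraic topology in codimension at least four \cite{EM,Gr86}. In codimension two his method gives immersions, and embeddings near a polyhedron of positive codimension, but it does not cross the top cells. On the contact side the existence problem has since been solved: for overtwisted targets by Borman--Eliashberg--Murphy \cite{BEM}, and for all targets of dimension at least five by Casals--Pancholi--Presas \cite{CPP}, by means of a Legendrian Whitney trick. On the symplectic side there is a true obstruction, because a symplectic submanifold of codimension two can be made holomorphic and then meets holomorphic curves positively \cite{Gr85}. The general existence theorem available is Donaldson's \cite{Don}, which produces submanifolds dual to large multiples of the symplectic class and does not let one prescribe them. We show that a single overtwisted end removes every non-topological obstruction to existence.

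Throughout, $(X,\omega)$ is a connected symplectic manifold without boundary, of dimension $2n+2$ with $n\geq2$. A \emph{symplectic hypersurface} is a closed symplectic submanifold of real codimension two. An \emph{overtwisted end} of $X$ is a closed subset symplectomorphic to $((0,1]\times Y,d(r\alpha))$, where $(Y,\ker\alpha)$ is a closed connected overtwisted contact manifold. An open set \emph{contains the end} if it contains $(0,\e]\times Y$ for some $\e>0$. Such an end can be created inside any Darboux ball, see Subsection \ref{ssec:open}. Our main result is the following.

\begin{theorem}[Symplectic Whitney Trick]\label{thm:whitney}
Let $X$ have an overtwisted end, let $O\subseteq X$ be a connected open set which contains the end, and let $N\subseteq X$ be a symplectic hypersurface. If a compactly supported smooth isotopy moves $N$ into $O$, then so does a compactly supported Hamiltonian isotopy.
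\end{theorem}

For instance, $O$ may be the complement of a closed Lagrangian, which gives the symplectic counterpart of \cite[Theorem 1]{CPP}. It may be the complement of a second symplectic hypersurface. It may also be a thin neighborhood of any smoothly isotopic copy of $N$, joined to the end by a thin tube. Without the end, the corresponding statement fails in every dimension, see Remark \ref{rem:rigid}.

A \emph{formal isosymplectic embedding} $(f,F_s):(N,\sigma)\to(X,\omega)$ consists of an embedding $f$ with $f^*[\omega]=[\sigma]$ and a homotopy of monomorphisms $F_s:TN\to TX$ covering $f$, such that $F_0=df$ and $F_1^*\omega=\sigma$. We apply Theorem \ref{thm:whitney} to realize these data.

\begin{theorem}\label{thm:main}
Let $X$ have an overtwisted end, and let $(N,\sigma)$ be a closed connected symplectic manifold with $\dim X=\dim N+2\geq6$. Every formal isosymplectic embedding $(f,F_s):(N,\sigma)\to(X,\omega)$ is homotopic, through formal isosymplectic embeddings, to an isosymplectic embedding. The latter can be chosen inside any connected open set containing $f(N)$ and the end.
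\end{theorem}

The hypersurface so obtained is smooth and closed, and both its symplectic form and its smooth isotopy class are prescribed. For a target without an overtwisted end, the failure of the $h$-principle can be concentrated at one point.

\begin{corollary}\label{cor:point}
Let $X$ be arbitrary, $(N^{2n},\sigma)$ closed and connected, $(f,F_s):(N,\sigma)\to(X,\omega)$ a formal isosymplectic embedding, and $o\in X\setminus f(N)$. Then $f$ is homotopic to a continuous map $g$ such that $S=g^{-1}(o)$ is a closed isotropic submanifold of dimension $n-1$, possibly empty, and $g|_{N\setminus S}$ is a smooth isosymplectic embedding.
\end{corollary}

To our knowledge, these are the first $h$-principles for closed symplectic submanifolds of codimension two. They belong with the theorems of Eliashberg--Murphy on Lagrangians with a loose concave end \cite{EMcaps} and on symplectic cobordisms with an overtwisted concave end \cite{EMcob}. Theorem \ref{thm:main} is the symplectic analogue of the embedding theorems for overtwisted contact targets \cite{BEM,CaP}. For further work on contact submanifolds of codimension two see \cite{Av,CaE,HH,PP}. The idea of inserting an overtwisted piece by $(+1)$-surgery, applying \cite{BEM} there, and disposing of the piece afterwards is taken from \cite{CPP}. Our way of disposing of it is close to the construction of Weinstein concordances in \cite{CMP}. The new difficulty is that no symplectic form of the parametric $h$-principle of \cite{BEM} is available, and that a symplectic manifold, unlike a contact manifold, offers only a limited amount of room.

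We treat existence only. We do not prove that formally isotopic hypersurfaces are isotopic, we do not treat $\dim X=4$, and we make no claim on the local structure of the singular point in Corollary \ref{cor:point}.

{\bf Organization.} Theorem \ref{thm:whitney} is proved in Section \ref{sec:whitney}. Theorem \ref{thm:main} and Corollary \ref{cor:point} are deduced from it in Section \ref{sec:main}. We write $\Op(A)$ for an unspecified neighborhood of $A$, and $W=\R^{2n-2}$ with its standard form $\omega_W$ and the maximum norm. Hamiltonian fields are defined by $\iota_{X_H}\omega=dH$, and $\Fl^t_H$ is the flow of $X_H$.

\section{Symplectic Whitney trick}\label{sec:whitney}

Let us outline the argument. A smooth isotopy is a composition of shears, each of which changes a single Darboux coordinate $y$. At a typical point $N$ has the form $\{p=0,\ y=g(w,s,x)\}$, and it is symplectic because $\dd_sg>0$. A shear adds a function to $g$ and destroys this inequality. To restore it, symplectic area must be carried along the $s$-lines, and a graph can do this only by moving far in the $y$-direction. We carry the area along a large number of thin bands instead. Using an overtwisted end, each band can be pushed through a window of arbitrarily small height (Subsection \ref{ssec:window}). This needs much room at the two extremities of the band, but a fixed amount, which becomes negligible as the number of bands grows (Subsection \ref{ssec:plug}). The auxiliary ends used for the bands are finally absorbed by the given one (Subsection \ref{ssec:open}).

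We use the following three results.
\begin{enumerate}
\item[(F1)] \cite[Theorems 1.1 and 1.2]{BEM}. Let $A\subseteq M$ be closed. An almost contact structure on $M$ which is contact near $A$ is homotopic, relative to $A$, to a contact structure. If $M\setminus A$ is connected, the space of contact structures which are prescribed near $A$ and near an overtwisted disk in $M\setminus A$ is weakly equivalent, by inclusion, to the corresponding space of almost contact structures.
\item[(F2)] \cite{Mur,CMP}. In dimension at least five, every Legendrian is formally isotopic to a loose one, and formally isotopic loose Legendrians are Legendrian isotopic. A Legendrian in the complement of an overtwisted disk is loose.
\item[(F3)] \cite[Theorem 1.1]{CMP}. Contact $(+1)$-surgery on a loose Legendrian sphere is overtwisted.
\end{enumerate}
Recall also that an isotopy $N_t$ of symplectic hypersurfaces is induced by a compactly supported Hamiltonian isotopy. Indeed, its velocity can be taken $\omega$-orthogonal to $N_t$, and it is then the Hamiltonian field of a function vanishing on $N_t$.

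\subsection{Opening a manifold at a point}\label{ssec:open}

Let $\La$ be a Legendrian sphere in a contact manifold $Y^{2n+1}$, and let $SY$ be the symplectization. Denote by $\CC(Y,\La)$ the Weinstein cobordism, completed at both ends, with positive end $Y$ and a single critical handle whose belt sphere is $\La$. Its negative end is the $(+1)$-surgery $Y_\La$. The stable manifold $K$ of the critical point is a properly embedded Lagrangian plane. The Liouville flow identifies the complement of $K$ with $SY$, and the complement of the unstable manifold with $SY_\La$. The two identifications agree away from a neighborhood of $\La$. Thus $\CC(Y,\La)=SY\cup K$, where the gluing is determined by a standard neighborhood of $\La$, which we regard as part of the data.

In the symplectization of a Darboux ball $D$, change the Liouville field in a compact set so as to create a cancelling pair of critical points of indices $n$ and $n+1$ \cite[Section 12.6]{CE}. Let $\La_0\subseteq D$ be the belt sphere of the second one. For any $Y\supseteq D$, following the new Liouville flow downwards gives a symplectic embedding
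\begin{equation}\label{eq:iota}
\iota:\CC(Y,\La_0)\longrightarrow SY
\end{equation}
which is the identity at high levels. From now on $\La\subseteq D$ is a loose sphere formally isotopic to $\La_0$. The surgered ball $D_\La$ is overtwisted by (F3).

If $D\subseteq S^{2n+1}$, then $\CC(S^{2n+1},\La)=(\C^{n+1}\setminus0)\cup K$. Given a Darboux chart centered at $o\in X$, we may therefore glue $K$ to $X\setminus o$. The result $X_o$ is the \emph{opening} of $X$ at $o$. It is symplectic, it has an overtwisted end, and collapsing $K$ to $o$ is a continuous map $\pi:X_o\to X$. Since the Liouville flow rescales the model, the chart need only be symplectic up to a positive constant. We can open at finitely many points at once.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $X$ have an overtwisted end, and let $X'$ be its opening at finitely many points. Let $f_t:N\to X'$ be an isotopy of embeddings of a closed $2n$-manifold, with $f_0(N)$ disjoint from the planes $K$. Let $O\subseteq X$ be a connected open set containing the end, the opened points, and $\pi(f_1(N))$. Then there is a smooth family of symplectic embeddings $J_t:\Op(f_t(N))\to X$ such that $J_0=\pi$ and $J_1(f_1(N))\subseteq O$.
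\end{lemma}

\begin{proof}
By induction we may assume that there is one point $o$. Choose an embedded arc $A_1\subseteq O\setminus o$ which is a radial ray near $o$, in a direction outside $\overline D$, and a vertical ray in the end $(0,1]\times Y$. In $X_o$ it is a properly embedded line, and by general position we take it disjoint from $f_1(N)$.

An arc is isotropic. By the isotropic neighborhood theorem, $A_1$ is the core of a Weinstein $1$-handle joining a small ball around $o$ to the end. The union is a Weinstein cobordism $U$ with positive boundary $Y_+=Y\#S^{2n+1}\supseteq D$. The Liouville flow identifies $U\setminus(A_1\cup o)$ with $(0,1]\times Y_+$, and hence identifies $U_o\setminus A_1$ with the part of $\CC(Y_+,\La)$ below $Y_+$.

The ball $D$ misses an overtwisted disk of $Y_+$. By (F2) there is a contactomorphism of $Y_+$ which takes $\La$ to $\La_0$, together with their standard neighborhoods. Conjugate (\ref{eq:iota}) by its lift, and then by the Liouville flow. For any $\e>0$, this gives a symplectic embedding $\CC(Y_+,\La)\to SY_+$ which is the identity above the level $\e$. Extending it by $\pi$, we get a symplectic embedding
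$$j:X_o\setminus A_1\longrightarrow X.$$
It equals $\pi$ outside $\pi^{-1}(U_\e)$, where $U_\e$ is the part of $U$ below the level $\e$, and it maps the rest into $U_\e$. For small $\e$ we have $U_\e\subseteq O$.

Drag $A_1$ backwards by a compactly supported ambient isotopy extending $f_t$. This gives arcs $A_t$ disjoint from $f_t(N)$ and independent of $t$ near both ends. Since $2+(n+1)<2n+2$, we may perturb them to miss $K$. They then form an isotopy of arcs in $X\setminus o$. The contraction of its velocity with $\omega$ is the differential, along $A_t$, of a function which vanishes near $o$ and is locally constant outside a compact set. So there is a compactly supported symplectic isotopy $\Xi_t$ of $X$, equal to the identity near $o$, with $\Xi_1=\id$ and $\Xi_t(A_1)=A_t$. It lifts to $X_o$. Put $J_t=\Xi_t\circ j\circ\Xi_t^{-1}$. The compact set $\Xi_0^{-1}(f_0(N))$ misses $A_1\cup K$, so it misses $\pi^{-1}(U_\e)$ for small $\e$. Therefore $J_0=\pi$.
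\end{proof}

\subsection{Passing through a thin window}\label{ssec:window}

Let $\Sigma$ be a surface, and let $\A$ be a $1$-form on $W\times\Sigma$ which vanishes on $TW$. Its graph $\Gamma(\A)\subseteq W\times T^*\Sigma$ has codimension two, and the induced form is $\omega_W+d\A$. We call $\A$ \emph{flat} if $(\omega_W+d\A)^n=0$. If $\A$ is flat and $\vartheta$ is a $1$-form on $\Sigma$, then
\begin{equation}\label{eq:tilt}
(\omega_W+d\A+d\vartheta)^n=n\,\omega_W^{n-1}\wedge d\vartheta.
\end{equation}
Hence $\Gamma(\A+\vartheta)$ is symplectic whenever $d\vartheta$ is an area form, however small.

A smooth map $\Psi$ from $\Sigma$ to the group of compactly supported Hamiltonian diffeomorphisms of $W$ defines a flat form $\A_\Psi$, as in \cite{Ban}. Its value on a vector $V\in T\Sigma$ is the compactly supported Hamiltonian of $(\dd_V\Psi)\circ\Psi^{-1}$. To see flatness, pull $\omega_W+d\A_\Psi$ back by $(w,z)\mapsto(\Psi_z(w),z)$. The result is closed and has no mixed terms, so its $\Sigma$-component is independent of $w$. This component vanishes for large $w$, so the pull-back is $\omega_W$.

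In this subsection $\Sigma=\R^2$ has coordinates $(\zeta,r)$, and covectors are written $v\,d\zeta+u\,dr$. A function $H(w,\zeta)$ gives the flat form $H\,d\zeta$, whose graph we picture as a band running in the $r$-direction. The next statement lowers its height $v$ near $r=1$.

\begin{proposition}[Window]\label{prop:window}
For every $\theta\in(0,1)$ there are $\delta>0$, $L>5$, an opening of $W\times T^*\R^2$ at a point $o$, and a compactly supported Hamiltonian diffeomorphism $\Phi$ of the opened manifold, equal to the identity near the zero section, with the following property. Put
$$\RR=\{|w|,|\zeta|,|r-1|<L\}\setminus\{|r-1|\leq\delta,\ \max(|w|,|\zeta|)\geq5\}.$$
To each function $H(w,\zeta)$ supported in $\{|w|,|\zeta|\leq1\}$ with $|H|,|dH|\leq1$, one can assign a flat form $\A_H$, depending smoothly on $H$ and with $\A_0=0$, such that:
\begin{enumerate}
\item[1.] The point $o$, the support of $\Phi$ and the support of $\A_H-H\,d\zeta$ lie over a fixed compact subset of $\RR$, and $o\notin\Gamma(\A_H)$.
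\item[2.] On the set $\pi(\Phi(\Gamma(\A_H)))\cup\{o\}$ we have $|u|,|v|<L$, and $|v|<\theta$ wherever $|r-1|\leq\delta$.
\end{enumerate}
\end{proposition}

The only flexible ingredient is the following consequence of (F1), whose proof we give after that of the proposition.

\begin{lemma}\label{lem:squeeze}
Let $M_0$ be a relatively compact open subset of a contact manifold $(M,\xi)$, let $E,B\subseteq M$ be closed, and let $\psi_t$ be a smooth isotopy supported in $M_0$ with $\psi_1(E)\cap B=\emptyset$. Suppose that $M_0$, $M_0\setminus E$ and $M_0\setminus B$ are connected, and that $M_0\setminus(E\cup B)$ contains an overtwisted disk disjoint from the support of $\psi_t$. Then there is a contact isotopy $\varphi_t$ supported in $M_0$ with $\varphi_1(E)\cap B=\emptyset$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:window}]
Lemma \ref{lem:squeeze} gives no control on conformal factors. We therefore first replace the band by a cone, for which they are irrelevant.

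\emph{Step 1: the forms $\A_H$.} Let $\gamma(\zeta)$ be the isotopy generated by $H$, with $\gamma=\id$ for $\zeta\leq-1$. Given a positive function $m(\zeta,r)$, put $\Psi_{(\zeta,r)}(w)=m\cdot\gamma(\zeta/m)(w/m)$ and $\A_H=\A_\Psi$. Differentiating,
\begin{equation}\label{eq:AH}
\A_H=m\,H(w/m,\zeta/m)\,d\zeta+m\,P(w/m,\zeta/m)\,dm,\qquad P=-\zeta H+2S\circ\gamma^{-1}.
\end{equation}
Here $S=\int_{-1}^\zeta(H+\lambda_W(X_H))\circ\gamma$ is the primitive of $\gamma^*\lambda_W-\lambda_W$, and $\lambda_W$ is the radial Liouville form. Thus $P$ vanishes for $|w|\geq1$, and $|P|$ is bounded by a constant depending only on $n$.

Fix a cut-off function $\rho$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Let $0<r_0<1/2$ and $r_1>2$ be constants, to be chosen in Step 3. Take a positive function $m_0$ on $\R$ with $|m_0'|\leq1$, equal to $r$ on $[r_0,r_1]$ and to $1$ outside a compact set, and define
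$$m^2=1+(m_0(r)-1)\,\rho\big(\zeta/\sqrt{1+r^2}\big).$$
Then $|\dd_r(m^2)|$ is bounded independently of $r_0$ and $r_1$. Consequently $\Gamma(\A_H)\subseteq\{|u|\leq u_0\}$, for a constant $u_0$ independent of $H$, $r_0$ and $r_1$.

\emph{Step 2: a contact isotopy.} The Liouville flow $(w,\zeta,v,r,u)\mapsto(\sqrt t\,w,\sqrt t\,\zeta,\sqrt t\,v,tr,u)$ identifies $\{r>0\}$ with the symplectization of the standard contact space $\R^{2n+1}=\{r=1\}$. In the latter, consider
\begin{gather*}
V=\{|w|,|\zeta|,|v|<2,\ |u|<u_0+3\},\qquad V_0=\{v=u=0\},\qquad B=\{|v|\geq\theta/2\},\\
E=\{|w|\leq1,\ |u|\leq u_0\}\cap\big(\{|\zeta|,|v|\leq1\}\cup\{v=0\}\big).
\end{gather*}
We have $m=\sqrt r$ when $r\in[r_0,r_1]$ and $|\zeta|\leq2\sqrt r$. So, by (\ref{eq:AH}), the part of $\Gamma(\A_H)$ in $[r_0,r_1]\times V$ is the cone over $\{v=H,\ u=P/2\}$. This slice is contained in $E\cup V_0$.

Let $D\subseteq V\setminus B$ be a small Darboux ball around the point $w=\zeta=v=0$, $u=u_0+2$, and let $V_\La$ be obtained from $V$ by replacing $D$ with $D_\La$. There is a smooth isotopy which changes only the coordinate $v$, is supported in $V\cap\{v\neq0,\ |u|<u_0+1\}$, and moves $E$ off $B$. The set $M_0=V_\La\setminus V_0$ is connected, and so are $M_0\setminus E$ and $M_0\setminus B$. Lemma \ref{lem:squeeze} gives a contact isotopy $\varphi_t$, supported in $M_0$, such that
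\begin{equation}\label{eq:squeezed}
\varphi_1(E\cup V_0)\cap B=\emptyset.
\end{equation}

\emph{Step 3: the map $\Phi$.} Lift $\varphi_t$ to a Hamiltonian isotopy of the symplectization $SV_\La$. Multiply its Hamiltonian by a compactly supported function of $r$ which equals $1$ along all the trajectories ending in $\{|r-1|\leq1/2\}$. Let $\Phi$ be the time-one map, and choose $r_0,r_1$ so that it is supported in $(r_0,r_1)\times V_\La$.

We embed this set in an opening of $W\times T^*\R^2$. The map $(r,u)\mapsto\sqrt{2r}\,e^{-iu}$ identifies $SD$ with a cone in $\C^{n+1}$, lying over a narrow sector of the last factor $\C$. Choose an area-preserving embedding, into the half-plane $\{u>u_0\}$, of the union of this sector with a small disk around $0$. We require that it invert the preceding map where $r\geq r_0$, and send the remaining part to a bounded subset of $\{r<r_0\}$. Its product with the identity is a Darboux chart, defined near the cone and its vertex. Let $o$ be the image of the vertex, and open at $o$ by means of this chart.

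The opened manifold contains $SD_\La\subseteq\CC(S^{2n+1},\La)$, and $\pi(SD_\La)\subseteq SD\cup\{r<r_0,\ u>u_0\}$. Hence $(r_0,r_1)\times D_\La$ and $(r_0,r_1)\times(V\setminus D)$ fit together to an embedded copy of $(r_0,r_1)\times V_\La$, and $\Phi$ extends by the identity. The graph $\Gamma(\A_H)$ misses $o$ and $\pi(SD_\La)$, because it lies in $\{|u|\leq u_0\}$. The map $\Phi$ is the identity near the zero section, which meets $(r_0,r_1)\times V_\La$ inside the cone over $V_0$.

\emph{Step 4: the estimates.} Let $\delta$ be small, and consider a point of $\Phi(\Gamma(\A_H))$ whose projection has $|r-1|\leq\delta$. If it lies in $(r_0,r_1)\times D_\La$, its projection lies in $SD$. If it lies in $(r_0,r_1)\times(V\setminus D)$, it belongs to the cone over $\varphi_1(E\cup V_0)$, and (\ref{eq:squeezed}) applies. In both cases $|v|<\sqrt r\,\theta/2<\theta$. In the remaining case it is a point of $\Gamma(\A_H)$ with $|w|\geq2\sqrt r$ or $|\zeta|\geq2\sqrt r$. There the first term of (\ref{eq:AH}) vanishes and $\dd_\zeta m=O(\delta)$, so again $|v|<\theta$.

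In the slab $|r-1|\leq\delta$, the supports of $\Phi$ and of $\A_H-H\,d\zeta$ lie in $\{|w|,|\zeta|\leq9/2\}$. All the other assertions hold for $L$ large, since these supports and the forms $\A_H$ are bounded uniformly in $H$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:squeeze}]
All structures below equal $\xi$ near $M\setminus M_0$ and near the overtwisted disk. Put $\xi_t=\psi_t^*\xi$ and $B'=\psi_1^{-1}(B)$, which is disjoint from $E$. For a function $\chi:M\to[0,1]$, let $\xi^\chi$ be the almost contact structure which equals $\xi_{\chi(z)}$ at each point $z$. Choose $\chi=0$ near $E$ and $\chi=1$ near $B'$. By (F1), $\xi^\chi$ is homotopic relative to $E\cup B'$ to a contact structure $\xi'$.

Combine this homotopy with $\xi^{t\chi}$ and with $\xi^{\chi+t(1-\chi)}$. We obtain a path from $\xi$ to $\xi'$ which is constant near $E$, and a path from $\xi'$ to $\xi_1$ which is constant near $B'$. By (F1), both can be deformed to paths of contact structures with the same properties. Their concatenation is formally homotopic to the path $\xi_t$, and by (F1) it is homotopic to it through paths of contact structures.

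Gray's theorem, applied to the two paths, gives diffeomorphisms $g'$ and $g''$ with $g'=\id$ near $E$, $g''=\id$ near $B'$, and $(g''g')_*\xi=\xi_1$. Thus $\varphi_1=\psi_1g''g'$ is a contactomorphism with $\varphi_1(E)\cap B=\emptyset$. Gray's theorem, applied to the homotopy of paths, connects $\varphi_1$ through contactomorphisms to $\psi_1g_1$, where $g_t$ is the Gray isotopy of $\xi_t$. Finally, $\psi_tg_t$ is a contact isotopy.
\end{proof}

\subsection{The plug}\label{ssec:plug}

Now let $\Sigma=\R^2$ have coordinates $(s,x)$, and write covectors as $p\,ds+y\,dx$, so that $\omega=\omega_W+dp\wedge ds+dy\wedge dx$. Fix a smooth step function $\varsigma:\R\to[0,1]$, rising from $0$ to $1$, with $\varsigma'>0$ exactly on $(-1,1)$. Fix also a function $\mu(x)$ decreasing from $1$ to $0$, with $\mu'$ supported in $(4,5)$.

A \emph{profile} is a function $\eta=\varsigma(6\eta_0-3)$, where $\eta_0:\R\to[0,1]$ is a bump function which rises from $0$ to $1$ and falls back to $0$, with $\eta_0'\neq0$ wherever $0<\eta_0<1$.

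\begin{proposition}[Plug]\label{prop:plug}
Let $\beta\in C_c^\infty(W)$, let $\eta$ be a profile, and let $Q$ be a bounded neighborhood of $\supp\beta\times\supp\eta_0$. For every $\e>0$ there is $h_0>0$ such that the following holds for $0<h<h_0$ and all sufficiently small $\kappa>0$. Put
$$G=h\,\beta(w)\eta(s)\mu'(x),\qquad U=\{(w,s)\in Q,\ 0<x<5,\ |p|<\e,\ |y|<\e h\}.$$
After opening at finitely many points of $U\cap\{x<3\}$, there is a smooth family of submanifolds $N_\tau$, $\tau\in[0,1]$, such that $N_0=\{p=0,\ y=\kappa s\}$, the submanifold $N_\tau$ is symplectic for $\omega+\tau\,dG\wedge dx$, and $N_\tau=N_0$ outside a compact subset of $\pi^{-1}(U)$.
\end{proposition}

The graph $y=\kappa s-\tau G$ is symplectic for this form, but it has height of order $h$. The content of the proposition is the bound $\e h$.

\begin{proof}
The constants are chosen in the following order: $c>0$, depending only on $\beta$; then $\theta$, which determines $\delta$ and $L$ through Proposition \ref{prop:window}; then $h$; then a large integer $M$; and finally $\kappa$. We put
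$$t=h/M,\qquad a=\sqrt{t/c}\leq1.$$

\emph{Step 1: cells and layers.} Choose a partition of unity on $W$ of the form $\rho_\nu(w)=\rho((w-w_\nu)/a)$, where $w_\nu=a\nu/2$, $\nu\in\Z^{2n-2}$, and $\rho$ is a fixed function supported in $\{|w|\leq1/2\}$. Give $\nu$ a \emph{color} $j(\nu)\in\{0,\dots,k-1\}$, namely its class modulo $24$. Give it also a \emph{subcolor} $l(\nu)\in\{1,\dots,k'\}$, namely its class modulo an integer larger than $4L$. Distinct centers of the same color are at least $12a$ apart. Distinct centers of the same subcolor are more than $2La$ apart.

Let $\mu_0(x)$ rise from $0$ to $1$ inside $(0,1)$, with $\mu_0'>0$ wherever $0<\mu_0<1$. For $x\leq4$ put $z_0=\eta_0(s)\mu_0(x)$ and $z=\varsigma(6z_0-3)$. Thus $z=\eta(s)$ for $x\geq1$. The set $\{1/3\leq z_0\leq2/3,\ x\leq4\}$ is a U-shaped strip on which $dz_0\neq0$. Fix a function $\lambda$ such that $(\lambda,z_0)$ are coordinates on the strip, with $\lambda=\pm x$ on the two legs $\{x\geq3/2\}$.

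For $0\leq i<M$ and each $\nu$, put $b=kMz-ki-j(\nu)$. The \emph{layer} of $(i,\nu)$ is the thin U-shaped strip $\{0<b<1\}$. It depends only on $i$ and the color, and distinct layers are disjoint. Define
$$\zeta_{i,\nu}=\frac{b-b_\nu(x)}{d(x)},\qquad
(b_\nu,d)=\begin{cases}\big(\tfrac12,\tfrac1{12}\big)&x\leq2,\\[2pt]
\big(\tfrac{2l(\nu)-1}{2k'},\tfrac1{4Lk'}\big)&x\geq\tfrac52,\end{cases}$$
where for $2\leq x\leq5/2$ we interpolate convexly between the two pairs. The set $\{|\zeta_{i,\nu}|\leq5\}$ lies in the layer. For $x\geq5/2$ so does $\{|\zeta_{i,\nu}|\leq L\}$, and these sets are disjoint for different subcolors.

\emph{Step 2: a flat form made of bands.} Let $\chi(x)$ rise from $0$ to $1$ inside $(3,4)$. For $x\leq4$ set
$$Z=(1-\chi)\sum_{i,\nu}\rho_\nu(w)\,\varsigma(\zeta_{i,\nu})+\chi Mz.$$
Over the region $\{i\leq Mz\leq i+1\}$ we have $i\leq Z\leq i+1$. There we regard $\beta\cdot(Z-i)$ as a Hamiltonian on $W$ depending on the parameters $(s,x)$, and define
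$$\Psi=\Fl^{\tau t}_{\beta(Z-i)}\circ\Fl^{i\tau t}_\beta.$$
Near $\{Mz=i\}$ the function $Z$ is independent of $w$, so that $\Psi=\Fl_\beta^{\tau tZ}$. Hence the definitions fit together smoothly. Near $x=4$ we have $\Psi=\Fl_\beta^{\tau h\eta}$, and for $x\geq4$ we continue by $\Psi=\Fl_\beta^{\tau h\eta\mu}$. The flat form $\B=\A_\Psi$ has compact support in $Q\times(0,5)$, and
\begin{equation}\label{eq:B}
\B=\int_0^{\tau t}(\beta\,d_\Sigma Z)\circ\Fl^{-t'}_{\beta(Z-i)}\,dt'\quad(x\leq4),\qquad
\B=\tau h\beta\eta'\mu\,ds+\tau G\,dx\quad(x\geq4).
\end{equation}
Put $\A=\B-\tau G\,dx$. The form $\omega+\tau\,dG\wedge dx$ restricts to $\omega_W+d\B+\kappa\,ds\wedge dx$ on $\Gamma(\A+\kappa s\,dx)$. This graph is therefore symplectic, by (\ref{eq:tilt}).

Let $x\leq3$, fix $(i,\nu)$, and put $w'=(w-w_\nu)/a$ and $\zeta=\zeta_{i,\nu}$. Over the layer and for $|w'|\leq2$, we have
$$Z-i=\rho_\nu\,\varsigma(\zeta)+\sum_{j(\nu')<j(\nu)}\rho_{\nu'}.$$
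Thus $\beta(Z-i)$ and $\beta\rho_\nu$ are functions of $(w',\zeta)$ alone, with $C^2$-norms bounded in terms of $\beta$ only. For the standard form in the variable $w'$, the time $t$ becomes $t/a^2=c$. We choose $c$ so small that the flows in (\ref{eq:B}) move $w'$ by less than $1/2$, and that the functions
$$H_{i,\nu}(w',\zeta)=\varsigma'(\zeta)\int_0^{\tau c}(\beta\rho_\nu)\circ\Fl^{-t'}_{\beta(Z-i)}\,dt'$$
satisfy $|H_{i,\nu}|,|dH_{i,\nu}|\leq1$. They are supported in $\{|w'|,|\zeta|\leq1\}$, they vanish for $\tau=0$, and
$$\A=\sum_{i,\nu}a^2H_{i,\nu}\,d\zeta_{i,\nu}\qquad(x\leq3).$$

\emph{Step 3: inserting the windows.} Let $r=r(\lambda)$ have positive derivative, with $r(\pm5/2)=1\pm\delta$ and $r(\pm3)=1\pm L$. Then $(\zeta_{i,\nu},r)$ are coordinates on the layer, and $(w',\zeta_{i,\nu},r)$ identify $\RR$ with a subset $\RR_{i,\nu}\subseteq W\times\{x<3\}$. The slab $|r-1|\leq\delta$ corresponds to $x\leq5/2$.

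The sets $\RR_{i,\nu}$ are pairwise disjoint. This is clear in different layers. Within one layer, they are separated in $W$ for $x\leq5/2$. For $x>5/2$ they are separated in $W$ if the subcolors agree, and in $\Sigma$ if they differ. For the same reason, only the term $(i,\nu)$ of $\A$ is non-zero over $\RR_{i,\nu}$. We keep only the finitely many $\nu$ with $\beta\rho_\nu\neq0$. For these $\RR_{i,\nu}\subseteq Q\times(0,3)$, once $M$ is large.

Identify the part of $W\times T^*\R^2$ over $\RR$ with the part over $\RR_{i,\nu}$ by
\begin{equation}\label{eq:lift}
p\,ds+y\,dx=a^2(v\,d\zeta_{i,\nu}+u\,dr).
\end{equation}
This identification is symplectic up to the factor $a^2$. Use it to transplant the opening of Proposition \ref{prop:window}. Over each $\RR_{i,\nu}$, replace $\Gamma(\A+\kappa s\,dx)$ by
$$\Phi\big(\Gamma(\A_{H_{i,\nu}}+a^{-2}\kappa s\,dx)\big),$$
and call the result $N_\tau$. It is an embedded submanifold by item 1 of Proposition \ref{prop:window}. It is symplectic by (\ref{eq:tilt}), because $G=0$ for $x\leq3$. The conditions $o\notin\Gamma(\A_H)$ and item 2 are open, and $\Phi$ is the identity near the zero section. So for small $\kappa$ these conditions persist for all $\tau$, and $N_0=\{p=0,\ y=\kappa s\}$.

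\emph{Step 4: the estimates.} Let $C_1=12k\max|\dd_xz|$, which does not depend on $\theta$. Let $C$ denote constants which may depend on $\theta$, but not on $h$ or $M$. Where $|\zeta_{i,\nu}|\leq L$ we have $|dr|\leq C$ and $|\dd_s\zeta_{i,\nu}|\leq CM$. Moreover $|\dd_x\zeta_{i,\nu}|\leq C_1M$ for $x\leq2$, whereas $|\dd_x\zeta_{i,\nu}|\leq C$ for $x\geq2$, because $z$ is independent of $x$ there. The region $x\leq2$ lies in the slab, where $|v|<\theta$. Since $Ma^2=h/c$, formula (\ref{eq:lift}) gives, up to the negligible term $\kappa s$,
\begin{equation}\label{eq:est}
|y|\leq C_1\theta h/c+Ch/M,\qquad|p|\leq Ch
\end{equation}
on the part of $\pi(N_\tau)$ over $\RR_{i,\nu}$, and also at the opened point.

The remaining parts of the bands with $x\leq3$ lie in $x\geq5/2$, and they satisfy the same bounds. For $3\leq x\leq4$ we have $|\dd_xZ|\leq\max|\chi'|$ and $|\dd_sZ|\leq CM$, so (\ref{eq:est}) follows from (\ref{eq:B}). For $x\geq4$ we have $\A=\tau h\beta\eta'\mu\,ds$, and (\ref{eq:est}) holds again. It remains to choose $\theta<\e c/2C_1$, then $h_0$ with $Ch_0<\e$, and then $M>4C/\e$ large.
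\end{proof}

\subsection{Shears}\label{ssec:shear}

Consider a Darboux box in $X$, with coordinates $(q,x,y)\in\R^{2n}\times\R^2$ and $\omega=\omega_q+dy\wedge dx$. A \emph{shear} is a diffeomorphism $T(q,x,y)=(q,x,y+F)$, where $F$ has compact support in the box and $1+\dd_yF>0$. For a function $G$ we write $\omega_G=\omega+dG\wedge dx$. The shears $T_\tau$ defined by $\tau F$ then satisfy $T_\tau^*\omega=\omega_{\tau F}$.

Let $N$ be a symplectic hypersurface. A function $G$ defined near $N$ is \emph{admissible} if it vanishes outside a compact subset of the box and $\dd_yG=0$. In that case $\omega_G^{n+1}=\omega^{n+1}$.

Let $U$ be an open subset of the domain of $G$ which contains $N\cap\supp G$. A \emph{solution for $G$ in $U$} consists of the following data, depending smoothly on $\tau\in[0,1]$: an opening of $(U\cup\Op(N),\omega_{\tau G})$ at finitely many points of $U$, and a symplectic hypersurface $N_\tau$ in it which equals $N$ outside a compact subset of $\pi^{-1}(U)$. We require that $N_0$ miss the planes $K$, and that it be joined to $N$ by an isotopy of symplectic hypersurfaces supported in $U$.

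\begin{proposition}\label{prop:solve}
Let $G$ be admissible, and suppose that each point of $N\cap\supp G$ is isolated in the intersection of $N$ with its $y$-line. Then $G$ has a solution in every $U$ as above.
\end{proposition}

The proof localizes $G$ by concentrating its different pieces on disjoint sets of levels of $x$.

\begin{lemma}\label{lem:mix}
Let $G=\sum e_i(x)G_i$ be a finite sum of admissible terms, with $\dd_yG_i=0$, whose supports meet $N$ inside an open set $U'\Subset U$. For $\Delta>0$, let $e_i^\Delta(x)$ be smooth functions, bounded independently of $\Delta$ and supported within distance $\Delta$ of $\supp e_i$, which have the same integrals as $e_i$ over all the intervals $[j\Delta,(j+1)\Delta]$. If $\Delta$ is small, a solution for $G^\Delta=\sum e_i^\Delta G_i$ in $U'$ yields a solution for $G$ in $U$.
\end{lemma}

\begin{proof}
The functions $E_i(x)=\int_0^x(e_i^\Delta-e_i)$ are $O(\Delta)$, and
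$$\omega_{\tau G^\Delta}-\omega_{\tau G}=-\tau\,d\Big(\sum E_i\,dG_i\Big).$$
The linear path between these two forms is uniformly bounded, since no derivative of $e_i^\Delta$ occurs in it, and it has constant volume form. Its Moser vector field is therefore $O(\tau\Delta)$. We obtain embeddings $\Theta_\tau$ of a fixed neighborhood of $N\cup\overline{U'}$, with $\Theta_0=\id$ and $\Theta_\tau^*\omega_{\tau G}=\omega_{\tau G^\Delta}$. They move points by $O(\Delta)$, and they are the identity near $N\setminus U'$. Push the solution forward by $\Theta_\tau$.
\end{proof}

In particular, suppose that $G=G_1+\dots+G_I$ with admissible terms. Choose functions $c_i(x)$, bounded by $2I$, with mean value $1$ on each interval $[j\Delta,(j+1)\Delta]$, and supported in pairwise disjoint open sets $S_i\subseteq\R$. The sets $S_i$ can be chosen to avoid any given closed set of measure zero. Solutions in disjoint sets can be combined, so we obtain the following principle.
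\begin{enumerate}
\item[$(*)$] To solve $G$ in $U$ it suffices, for small $\Delta$, to solve each $c_iG_i$ in $U'\cap\{x\in S_i\}$.
\end{enumerate}
Under the hypothesis of Proposition \ref{prop:solve}, such decompositions exist with arbitrarily small supports. Indeed, each point of $N\cap\supp G$ has arbitrarily small box neighborhoods $B\times J$, with $J$ a $y$-interval, such that $N\cap(\overline B\times\dd J)=\emptyset$. A bump function on $B$, multiplied by the characteristic function of $J$, is smooth and admissible near $N$. These functions give admissible partitions of unity.

\begin{proof}[Proof of Proposition \ref{prop:solve}]
We treat three cases of increasing generality.

\emph{Case 1.} Suppose that $N\cap\supp G$ lies in a Darboux chart $(w,s,p,x,y)$, with the same function $x$ and the same vector field $\dd_y$ as before, in which
\begin{equation}\label{eq:normal}
N=\{p=0,\ y=g(w,s,x)\},\qquad\dd_sg>0.
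\end{equation}
Fix $\e_0>0$ such that $\{|p|,|y-g|\leq\e_0\}$ lies in $U$ over a neighborhood of the support of $G|_N$. For small $|p|$, approximate $G$ within $\e_0/4$ by a finite sum
$$G'=\sum_{i=1}^I\beta_i(w)\eta_i(s)e_i(x),$$
where the $\eta_i$ are profiles and $e_i\geq0$. Riemann sums for the convolution of $G|_N$ with a product mollifier give such approximations, with all supports of diameter less than any prescribed $\e_1>0$. The maps $y\mapsto y+\tau(G'-G)$ pull $\omega_{\tau G}$ back to $\omega_{\tau G'}$. It is therefore enough to solve $G'$ in the set where $|p|$ is small and $|y-g|<\e_0/2$.

Divide each interval $[j\Delta,(j+1)\Delta]$ into $I$ equal parts. Parametrize the $i$-th part by $x'\in[-1,6]$, so that $dx=\ell\,dx'$ with $\ell=\Delta/7I$. Let $h_{ij}$ be the integral of $e_i$ over the whole interval, so that $0\leq h_{ij}\leq h:=\Delta\max_i\|e_i\|_\infty$. Put $e_i^\Delta=-h_{ij}\,\mu'(x')/\ell$ on the $i$-th part and $e_i^\Delta=0$ on the others. By Lemma \ref{lem:mix} it is enough to solve $\beta_i\eta_ie_i^\Delta$ in each part with $h_{ij}>0$ separately.

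Since $\dd_sg>0$, we can change $g$ inside this part so that it becomes $y_0+\kappa's$ near the support of $\beta_i$ and of the bump function defining $\eta_i$, for $x'\in[0,5]$. Here $y_0$ is a constant and $\kappa'>0$ is arbitrarily small. To do so, first flatten $g$ along the $s$-lines, keeping it increasing, and then interpolate with the old $g$ by a cut-off function of $(w,x')$. The change has size $O(\e_1)$ and takes place within distance $O(\e_1)$ of that support, uniformly in $\kappa'$ and $\Delta$. It preserves $\dd_sg>0$, so the linear interpolation is an isotopy of symplectic hypersurfaces. We take $\e_1$ so small that the change is less than $\e_0/8$.

Now apply Proposition \ref{prop:plug} to $-\beta_i$ and $\eta_i$, in the coordinates $x'$ and $y'=\ell(y-y_0)$, with $\tau$ replaced by $\tau h_{ij}/h$. The bound $|y'|<\e h$ means $|y-y_0|<7I\e\max_i\|e_i\|_\infty$. So a suitable $\e$ can be fixed independently of $\Delta$, and then $h<h_0$ for small $\Delta$. This gives the solution.

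\emph{Case 2.} Suppose that $\dd_y\notin TN$ and $dx|_{TN}\neq0$ at all points of $N\cap\supp G$. Near such a point, $N$ is a graph over a hypersurface of the $(q,x)$-space, whose slices at constant $x$ are hypersurfaces of the $q$-space. Choose Darboux coordinates $(w,s,p)$ on the $q$-space, depending smoothly on $x$, in which these slices are $\{p=0\}$. Adding a function of $(q,x)$ to $y$ makes $(w,s,p,x,y)$ a Darboux chart. In it $N=\{p=0,\ y=g\}$, and $\dd_sg\neq0$ because $N$ is symplectic. After changing the signs of $s$ and $p$ if necessary, we have (\ref{eq:normal}). A partition of unity and $(*)$ reduce this case to Case 1.

\emph{Case 3.} In general, let $z\in N\cap\supp G$ be a point at which $\dd_y\in T_zN$. As $N$ is symplectic, $dx\neq0$ on $T_zN$. So $N$ has a local parametrization $(\mathbf q(w,x,y),x,y)$, with $w\in\R^{2n-2}$. Choose vectors $\mathbf n_1,\mathbf n_2$ in the $q$-space which span a complement to the image of $\dd_w\mathbf q$ near $z$. Then $\dd_y$ is tangent to $N$ exactly where the $(\mathbf n_1,\mathbf n_2)$-component of $\dd_y\mathbf q$ vanishes.

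Choose a cut-off function $\chi(w,x,y)$, supported in $U'$ and equal to $1$ near $z$, and a small $\varrho>0$. Let $B_z$ be a neighborhood of $z$ on whose closure $\chi=1$ and the above component has length less than $\varrho/2$. For any function $m(x)$ with values in $[0,1]$, consider
\begin{equation}\label{eq:helix}
\mathbf q+\lambda\varrho\,\chi\,m(x)\big(\cos(y/\lambda)\,\mathbf n_1+\sin(y/\lambda)\,\mathbf n_2\big).
\end{equation}
As $\lambda\to0$, this perturbation has $C^0$-size $O(\lambda)$ and $C^1$-size $O(\varrho)+O(\lambda)$, where the first bound on the derivative does not depend on $m$. So $\varrho$ can be fixed in advance in such a way that, for every $m$ and all small $\lambda$, the linear path to (\ref{eq:helix}) is an isotopy of symplectic hypersurfaces. The perturbation does not change the function $x$ on $N$. The perturbed hypersurface is nowhere tangent to $\dd_y$ over $B_z$, wherever $m=1$.

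Write $G=\sum G_i$ so that each $N\cap\supp G_i$ either has no tangency with $\dd_y$ or lies in some $B_z$. By Sard's theorem we can apply $(*)$ with sets $S_i$ which avoid the critical values of $x$ on the relevant compact part of $N$. For each term of the second kind, perform (\ref{eq:helix}) with $m$ supported in $S_i$ and equal to $1$ near $\supp c_i$. Every $c_iG_i$ then falls under Case 2.
\end{proof}

\subsection{Proof of Theorem \ref{thm:whitney}}

The endpoint of a compactly supported isotopy is a composition of $C^1$-small diffeomorphisms supported in Darboux boxes. Each of these is a composition of diffeomorphisms which change one coordinate at a time, that is, of shears. The preimage of $O$ under a composition of shears is again connected and contains the end. By induction it is therefore enough to treat one shear $T$, with $T(N)\subseteq O$.

By the jet transversality theorem, after a $C^\infty$-small perturbation $N$ has finite order of contact with all the $y$-lines in a compact box containing $\supp F$. It then meets each of them in a finite set. Hence, for any $\e>0$, there is a function $\rho$ with values in $[0,1]$ which vanishes near $N$ and equals $1$ outside a subset of length at most $\e$ of each such line. Fix a bump function $b(y)$ of integral one, and replace $F$ by
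$$\int_{-\infty}^y\rho\cdot\big(\dd_yF-A(q,x)\,b\big)\,dy,\qquad A=\frac{\int\rho\,\dd_yF\,dy}{\int\rho\,b\,dy}=O(\e).$$
For small $\e$ the new function defines a shear which is $C^0$-close to $T$. Thus we may assume that $T(N)\subseteq O$ and that $F$ is admissible near $N$.

Proposition \ref{prop:solve} gives a solution $N_\tau$ for $F$ in a neighborhood $U$ of $N$ with $T(U)\subseteq O$. Push it forward by $T_\tau$. We obtain a family of openings of $(X,\omega)$, with a symplectic hypersurface in each of them. For $\tau=1$, the opened points and the projection of the hypersurface lie in $O$.

The Darboux charts defining these openings depend smoothly on $\tau$. Their germs are therefore the images of the germs for $\tau=1$ under a compactly supported Hamiltonian isotopy $\Xi_\tau$ with $\Xi_1=\id$. So $\Xi_\tau^{-1}T_\tau(N_\tau)$ is an isotopy of symplectic hypersurfaces in one fixed opening of $X$. Lemma \ref{lem:absorb} turns it into an isotopy of symplectic hypersurfaces in $X$, which starts at $\Xi_0^{-1}(N_0)$ and ends inside $O$. Since $\Xi_0^{-1}(N_0)$ is Hamiltonian isotopic to $N$, the proof is complete.\hfill$\Box$

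\section{Application to isosymplectic embeddings}\label{sec:main}

A formal embedding is genuine for another symplectic form on its tubular neighborhood, and that form can be deformed to $\omega$. Moser's method would carry the embedding along the deformation if the flow did not leave the neighborhood. Theorem \ref{thm:whitney} lets us bring the hypersurface back each time it drifts away.

\subsection{Proof of Theorem \ref{thm:main}}

We first reformulate the formal data. Let $g:N\to X$ be an embedding, and let $\omega_t$ be a path of non-degenerate forms on $g^*TX$ with $\omega_1=\omega$ and $g^*\omega_0=\sigma$. Choose bundle automorphisms $R_t$ with $R_1=\id$ and $R_t^*\omega=\omega_t$. Then
\begin{equation}\label{eq:formal}
F_s=R_{1-s}\circ dg
\end{equation}
is a homotopy as in the definition of a formal embedding. It is well defined up to homotopy, and the construction works in families. Every formal embedding arises in this way, since a homotopy of monomorphisms extends to a homotopy of automorphisms.

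Apply this to $(f,F_s)$. The non-degenerate form at time $0$ restricts to $\sigma$ on $TN$. It therefore extends to a symplectic form $\omega_0$ on an open tubular neighborhood $\mathcal T$ of $f(N)$, and $[\omega_0]=[\omega]$ because $f^*[\omega]=[\sigma]$. We take $\mathcal T$ inside the prescribed open set $O$. On an open manifold, the space of symplectic forms in a given cohomology class is weakly equivalent to the space of non-degenerate $2$-forms \cite[Theorem 10.2.2]{EM}. We may thus assume that the path $\omega_t$ consists of cohomologous symplectic forms on $\mathcal T$.

Choose smaller tubular neighborhoods $\mathcal T_1\Subset\mathcal T_2\Subset\mathcal T$ and a point $o\in\mathcal T_1\setminus f(N)$. After an isotopy supported near $o$, we have $\omega_t=\omega+d\beta_t$ with $\beta_t=0$ near $o$. Open all three neighborhoods at $o$, and denote the results by $\mathcal T_1'\subseteq\mathcal T_2'\subseteq\mathcal T'$. The forms $\omega_t$ extend to them, with a common overtwisted end.

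By Moser's method and the compactness of $\overline{\mathcal T_2}$, there is $\delta>0$ with the following property. For every $t_0$ and $t\in[t_0,t_0+\delta]\cap[0,1]$ there are embeddings $\psi_t:\mathcal T_2\to\mathcal T$, equal to the identity near $o$, such that
$$\psi_{t_0}=\id,\qquad\psi_t^*\omega_t=\omega_{t_0},\qquad\overline{\mathcal T_1}\subseteq\psi_t(\mathcal T_2).$$
Suppose that we have an $\omega_{t_0}$-symplectic hypersurface in $\mathcal T_1'$, and put $t_1=\min(t_0+\delta,1)$. The isotopy $\psi_t^{-1}$ moves the hypersurface smoothly, inside $\mathcal T_2'$, into the connected open set $\psi_{t_1}^{-1}(\mathcal T_1')$, which contains the end. By Theorem \ref{thm:whitney}, applied to $(\mathcal T_2',\omega_{t_0})$, a Hamiltonian isotopy moves it into the same set. We then apply $\psi_t$ for $t_0\leq t\leq t_1$, and arrive at an $\omega_{t_1}$-symplectic hypersurface in $\mathcal T_1'$.

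Starting with $f(N)$ at $t_0=0$, finitely many such steps give an isotopy $f_u:N\to\mathcal T'$ with $f_0=f$, and a function $t(u)$ running from $0$ to $1$, such that $f_u^*\omega_{t(u)}$ is symplectic. These forms are all cohomologous to $\sigma$. By Moser's theorem on $N$ we can reparametrize so that $f_u^*\omega_{t(u)}=\sigma$.

Apply (\ref{eq:formal}) to $f_u$ and the path $\omega_t$, $t\in[t(u),1]$. This gives a homotopy of formal isosymplectic embeddings into $(\mathcal T',\omega)\subseteq X_o$, from $(f,F_s)$ to the genuine embedding $f_1$. Finally, compose this homotopy with the symplectic embeddings $J_u$ of Lemma \ref{lem:absorb}. The result is a homotopy of formal isosymplectic embeddings into $X$, which starts at $(f,F_s)$ and ends at an isosymplectic embedding into $O$.\hfill$\Box$

\subsection{Arbitrary targets}

\begin{proof}[Proof of Corollary \ref{cor:point}]
The opening $X_o$ has an overtwisted end, and $(f,F_s)$ is a formal embedding into $X\setminus o\subseteq X_o$. Theorem \ref{thm:main} gives an isosymplectic embedding $f_1:N\to X_o$ isotopic to $f$. After a small Hamiltonian perturbation it is transverse to the Lagrangian plane $K$. Then $S=f_1^{-1}(K)$ is a closed isotropic submanifold of dimension $2n+(n+1)-(2n+2)=n-1$, and $g=\pi\circ f_1$ has the required properties.
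\end{proof}

In the contact setting of \cite{CPP}, the intersection which corresponds to $S$ is removed by the Legendrian Whitney trick. We close by explaining why some hypothesis on $X$ is unavoidable in the symplectic setting.

\begin{remark}\label{rem:rigid}
Let $N\subseteq\C P^{n+1}$ be a hyperplane, with lines of area one. Smoothly isotope it to a submanifold $N'$ which meets a small Darboux ball in $\{z_1=0\}$, with the coorientation opposite to the complex one. Let $L$ be the product torus in this ball whose circles all bound area $1/k$, with $k$ large. Let $O$ be a tubular neighborhood of $N'$ disjoint from $L$.

The class of the disk in the $z_1$-direction has the least positive area among all classes of disks with boundary on $L$. Its count of holomorphic disks is therefore independent of the tame almost complex structure, and it is non-zero, as one sees with a structure that is standard on the ball. A symplectic hypersurface in $O$ isotopic to $N$ would be homologous to $N'$ in $O$, so it would have intersection number $-1$ with this class. Choosing an almost complex structure for which it is holomorphic contradicts positivity of intersections. Thus neither Theorem \ref{thm:whitney} nor Theorem \ref{thm:main}, with its control on the position, holds for $\C P^{n+1}$.
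\end{remark}

\end{document}
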